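\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}

\title{Computing the Dimension of a Planar Poset is NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem $d$-\textsc{Dimension} asks whether a given poset embeds into $\R^d$ with the coordinatewise order. It has been known to be NP-complete since 1982, but its complexity has remained open for planar posets, that is, posets whose Hasse diagram can be drawn without crossings.

We show that computing the dimension of a planar poset is NP-hard. More precisely, for every fixed $d\ge 4$, $d$-\textsc{Dimension} is NP-complete for planar posets of height at most $2d$ whose diagram has maximum degree at most $6$. It follows that the dimension of planar posets cannot be approximated within a factor smaller than $5/4$, unless P${}={}$NP. The reduction treats dimension as a digraph coloring problem and transports colors along rows of small palettes. Since the problem is in P for $d\le 2$, the only value left undecided is $d=3$.
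\end{abstract}

\section{Introduction}

The \emph{dimension} of a finite poset $P$ is the least $d$ such that $P$ is isomorphic to a subposet of $\R^d$ with the coordinatewise order. The notion goes back to Dushnik and Miller \cite{DM}. We write $d$-\textsc{Dimension} for the problem of deciding whether the dimension is at most $d$. This problem is in P for $d\le 2$, and Yannakakis \cite{Y} proved it NP-complete for every $d\ge 3$.

This paper concerns \emph{planar} posets, whose Hasse diagram can be drawn without crossings. Their dimension has been studied since the 1970s, and strong structural bounds are known; see \cite{B1,B2} for the current state of the subject. These bounds make it plausible that planarity also helps algorithmically. Can the dimension of a planar poset be computed in polynomial time? To our knowledge no hardness result was known, even when $d$ is part of the input and only the undirected cover graph is required to be planar.

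\paragraph{Our results:} The answer is negative, unless P${}={}$NP. For every fixed $d\ge4$, we prove that $d$-\textsc{Dimension} is NP-complete for planar posets, even if the height and the degree are bounded and a crossing-free diagram is supplied (Theorem~\ref{thm:main}). Our argument does not cover $d=3$.

The starting point is that dimension is a special case of \textsc{Digraph Coloring}. Take the ordered incomparable pairs of $P$ as vertices, with an arc from $(x,y)$ to $(x',y')$ whenever $x\le y'$. By a lemma of Trotter and Moore \cite{TM}, the dimension of a poset that is not a chain is the least number of acyclic sets that cover this digraph. Harutyunyan, Lampis and Melissinos \cite{HLM} proved hardness of \textsc{Digraph Coloring} for very restricted digraphs by controlling the available colors with a bi-directed clique, which they call a palette. To bound the degree, they spread this palette over a long sequence of rows, each of which forces the colors of the next. We use the same idea to obtain planarity.

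In Section~\ref{sec:palette} we describe a palette for posets, based on a construction of Kelly \cite{K}. It can be drawn in place of one edge of a diagram, and it uses up all colors but one. In Section~\ref{sec:hardness} we arrange palettes in rows, forming ``ladders'' that transport the remaining color. Two ladders can cross in a planar diagram, and the crossing forces their colors to differ. This gives a reduction from coloring intersection graphs of curves.

There is one difficulty that does not arise for general digraphs. We do not get to choose the digraph: every incomparable pair of our poset is a vertex, and no color is spare for the pairs that we did not intend to create. We deal with these pairs geometrically in Section~\ref{sec:embedding}. The hyperplane of $\R^d$ with coordinate sum zero is an antichain, and for $d\ge4$ it has enough room to route all ladders without unwanted contacts.

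\paragraph{Other related work:} For general posets, $3$-\textsc{Dimension} is NP-complete already at height two \cite{FMP}, and dimension is very hard to approximate \cite{CLN}. A planar poset has dimension at most $2$ if it has a least and a greatest element \cite{BFR}, at most $3$ if it has one of them \cite{TM}, and at most $4$ if it has height two \cite{FLT}. Kelly \cite{K} showed that planar posets have unbounded dimension. Their dimension is at most linear in the height \cite{JMW}. Blake, Hodor, Micek, Seweryn and Trotter \cite{B1,B2} bound it in terms of the largest standard example that they contain. Representing a graph by points of a hyperplane, with each edge sent to the coordinatewise maximum of its ends, is familiar from Schnyder's work \cite{S}; we use a variant of this in Section~\ref{sec:embedding}.

\section{Definitions, Notation and Preliminaries}

We write $[d]=\{1,\dots,d\}$ and denote the unit vectors of $\R^d$ by $e_1,\dots,e_d$. Inequalities, minima and maxima of vectors are taken coordinatewise. The number $d$ is fixed, and constants hidden in asymptotic notation depend only on $d$.

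An \emph{embedding} of a poset $P$ is a map $f:P\to\R^d$ such that $x\le y$ if and only if $f(x)\le f(y)$. Coordinate $i$ \emph{reverses} the pair $(x,y)$ if $f_i(x)>f_i(y)$. Thus an order-preserving map is an embedding exactly when every pair with $x\not\le y$ is reversed by some coordinate.

\begin{remark}\label{rem:conflict}
If $x\le y'$ and $x'\le y$, then no coordinate of an embedding reverses both $(x,y)$ and $(x',y')$.
\end{remark}

Otherwise we would have $f_i(x)\le f_i(y')<f_i(x')\le f_i(y)<f_i(x)$.

The \emph{height} of a poset is the size of its largest chain. A drawing of a digraph is \emph{upward} if the ordinate strictly increases along every arc. A poset is \emph{planar} if the digraph of its cover relations has an upward drawing without crossings. The \emph{reachability order} of an acyclic digraph has $x\le y$ whenever there is a directed path from $x$ to $y$. All its cover relations are arcs, which gives the following.

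\begin{remark}\label{rem:planar}
If a digraph has an upward drawing without crossings, then its reachability order is planar.
\end{remark}

Consider the square grid with cells of side $20$. A \emph{wire} is a path that runs from left to right along horizontal sides and diagonals of cells. A \emph{wiring diagram} is a finite set of wires, no two of which share a grid point. Two wires can then meet only at the center of a cell, where one is \emph{rising} and the other is \emph{falling}. We call such a point a \emph{crossing}. In a column of the grid where two wires do not cross, their vertical distance is at least $20$. A \emph{$d$-coloring} gives each wire a color from $[d]$ so that wires that cross have different colors.

Hardness of coloring curves is due to Ehrlich, Even and Tarjan \cite{EET}. We end this section with a proof of the version that we need.

\begin{theorem}\label{thm:wires}
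For every $d\ge3$, it is NP-hard to decide whether a wiring diagram has a $d$-coloring.
\end{theorem}

\begin{proof}
We reduce from $3$-coloring a planar graph $G$ \cite{GJS}. In polynomial time one can represent the vertices of $G$ by disjoint horizontal bars, so that for each edge some vertical segment joins its two bars and meets no other bar \cite{RT,TT}. After a small perturbation, these segments have distinct abscissas and end in the interiors of the bars. For each edge, replace a short piece of the lower bar by a thin spike that follows the segment and just passes through the upper bar. We obtain $x$-monotone polygonal curves whose intersection graph is $G$.

Next add $d-3$ curves, one at a time. Each runs below all earlier curves, except that within the horizontal range of each earlier curve it has a spike reaching above all of them. A new curve therefore crosses all earlier ones. The resulting family is $d$-colorable if and only if $G$ is $3$-colorable.

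Discard curves without crossings, put the rest in general position, and sweep from left to right. Use one column of the grid for each crossing or endpoint, and keep the current curves on consecutive rows in their vertical order. At a crossing two neighboring curves exchange rows. At an endpoint the curves above it move by one row. This produces a wiring diagram of polynomial size with the same crossings.
\end{proof}

\section{A Planar Palette}\label{sec:palette}

From now on $d\ge4$. For $i\in[d-1]$ let
\[
A_i=\{i\},\qquad X_i=[i],\qquad B_i=[d]\setminus\{i\},\qquad Y_i=[d]\setminus[i].
\]
Note that $A_1=X_1$ and $B_1=Y_1$. We call the sets $A_i,X_i$ \emph{low} and the sets $B_i,Y_i$ \emph{high}, so a set is high exactly when it contains $d$.

A \emph{palette} is the following digraph on these sets and two terminals, the \emph{foot} $z$ and the \emph{head} $w$. It has the arcs $z\to Y_{d-1}$ and $X_{d-1}\to w$ and, for $2\le i\le d-1$, the arcs
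\[
X_{i-1}\to X_i,\quad A_i\to X_i,\quad A_i\to Y_{i-1},\quad
Y_i\to Y_{i-1},\quad Y_i\to B_i,\quad X_{i-1}\to B_i .
\]
Apart from the terminals, this is Kelly's construction \cite{K}.

\begin{lemma}\label{lem:palette}
A palette has the following properties.
\begin{enumerate}
\item Reachability among its sets is inclusion. Every low set reaches $w$, and $z$ reaches every high set, but $z$ does not reach $w$.
\item Given a segment from $z$ up to $w$, the palette has an upward crossing-free drawing in an arbitrarily thin parallelogram that has this segment as a diagonal.
\item Let $f$ be an embedding into $\R^d$ of a poset that contains the palette, with $A_i\not\le B_i$ for all $i$. Then at most one coordinate reverses $(z,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every arc between sets is an inclusion. Conversely, the inclusions are the following:
\begin{itemize}
\item $A_i,X_i\subseteq X_j$ and $Y_j\subseteq Y_i,B_i$, for $i\le j$;
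\item $X_i\subseteq B_j$ and $A_j\subseteq Y_i$, for $i<j$;
\item $A_i\subseteq B_j$, for $i\ne j$.
\end{itemize}
Those of the first two kinds are realized by paths along the $X$-chain or the $Y$-chain. One of the third kind passes through $X_i$ if $i<j$ and through $Y_j$ if $i>j$. The claims about the terminals follow, since a high set is never contained in a low one.

For the drawing, put $X_i$ at $(0,i)$, $Y_i$ at $(0,-i)$, $w$ at $(0,d)$ and $z$ at $(0,-d)$. For $i\ge2$ put $A_i$ at $(-i,-i)$ and $B_i$ at $(i,i)$. All arcs are then upward straight segments. The point $A_i$ lies inside the triangle $Y_iA_{i+1}X_{i+1}$, so the bent lines $Y_{i-1}A_iX_i$ are nested. The right half-plane is symmetric. Hence there are no crossings, and it remains to compress the drawing horizontally, scale it and shear it.

Finally, by Remark~\ref{rem:conflict} the $d-1$ pairs $(A_i,B_i)$ are reversed by $d-1$ different coordinates. If coordinate $j$ reverses $(A_i,B_i)$, then $f_j(z)\le f_j(B_i)<f_j(A_i)\le f_j(w)$.
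\end{proof}

\section{Hardness for Planar Posets}\label{sec:hardness}

\begin{theorem}\label{thm:main}
For every $d\ge4$, $d$-\textsc{Dimension} is NP-complete for planar posets. This holds even if the height is at most $2d$, the diagram has maximum degree at most $6$, and a crossing-free diagram is part of the input.
\end{theorem}

\begin{proof}
Membership in NP is clear. We reduce from the problem of Theorem~\ref{thm:wires}. Let $W$ be a wiring diagram in which every wire has a crossing. Let $n$ be an upper bound on its numbers of rows, columns and crossings. We may take $n$ larger than any given constant. Set $N=n^8$. A \emph{stretch} is the part of a wire between two consecutive crossings, so there are at most $2n$ stretches.

We construct a digraph $D$ around a set of vertices called \emph{joints}. A \emph{rung} $(z,w)$ is a new palette whose foot and head are the joints $z$ and $w$. A \emph{cap} on two joints is a new vertex with an arc from each of them. A \emph{cup} on two joints is a new vertex with an arc to each of them.

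For each crossing we create six joints $s,t,l^-,l^+,r^-,r^+$ and add the following (see Figure~\ref{fig:crossing}):
\begin{itemize}
\item the arcs $l^-\to l^+$ and $r^-\to r^+$;
\item the rungs $(s,l^-)$ and $(r^+,t)$, which belong to the rising wire, in this order;
\item the rungs $(l^+,t)$ and $(s,r^-)$, which belong to the falling wire, in this order;
\item \emph{inner} caps on $\{l^+,t\}$ and $\{r^+,t\}$, and \emph{inner} cups on $\{s,l^-\}$ and $\{s,r^-\}$.
\end{itemize}

For each stretch, let $(z_0,w_0)$ be the second rung of its wire at its left crossing, and let $(z_N,w_N)$ be the first rung of its wire at its right crossing. We add \emph{ordinary} rungs $(z_k,w_k)$, $k\in[N-1]$, each on two new joints. For every $k\in[N]$ we then add a \emph{link}, consisting of a cup on $\{z_{k-1},z_k\}$ and a cap on $\{w_{k-1},w_k\}$. The rungs of a wire, from left to right, form its \emph{ladder}.

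\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.4]
\foreach \sx in {1,-1}{
 \draw (\sx,-2)--(\sx,2);
 \foreach \sy in {1,-1}{
  \begin{scope}[xscale=\sx,yscale=\sy]
  \draw[line width=2pt] (1,2)--(0,3) (5,4)--(5,6);
  \draw (1,2)--(1,4)--(0,3)--(3,7)--(5,6) (1,2)--(3,1)--(5,4);
  \foreach \x/\y in {1/2,0/3,5/4,5/6} \fill (\x,\y) circle (6pt);
  \foreach \x/\y in {1/4,3/7,3/1} \draw[fill=white] (\x,\y) circle (5pt);
  \end{scope}}}
\node at (0,4.2) {$t$}; \node at (0,-4.2) {$s$};
\node at (1.9,2.5) {$r^+$}; \node at (1.9,-2.5) {$r^-$};
\node at (-1.8,2.5) {$l^+$}; \node at (-1.8,-2.5) {$l^-$};
\end{tikzpicture}
\caption{A crossing with the four nearest ordinary rungs. Joints are black, caps and cups are white, and thick segments are rungs. All arcs point upward.}\label{fig:crossing}
\end{figure}

The digraph $D$ has polynomial size. Let $P$ be its reachability order. The theorem follows from four properties.
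\begin{enumerate}
\item $D$ has an upward crossing-free drawing, computable in polynomial time. In particular, $P$ is a planar poset by Remark~\ref{rem:planar}.
\item The only comparabilities between distinct joints are $l^-<l^+$ and $r^-<r^+$ at each crossing. The sets of each palette are ordered by inclusion. A cap is the only common upper bound of its two joints, and a cup is the only common lower bound of its two joints. The height of $P$ is at most $2d$, and $D$ has maximum degree at most $6$.
\item If $P$ embeds into $\R^d$, then $W$ has a $d$-coloring.
\item If $W$ has a $d$-coloring, then $P$ embeds into $\R^d$.
\end{enumerate}

\noindent\textbf{Property 1.} By Lemma~\ref{lem:palette} it is enough to give a straight-line drawing in which each rung is a single upward segment. Take a crossing as the origin, and put
\[
s=(0,-3),\qquad t=(0,3),\qquad l^\pm=(-1,\pm2),\qquad r^\pm=(1,\pm2).
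\]
In the first quadrant put the inner cap at $(1,4)$. If a stretch leaves through this quadrant, draw its nearest ordinary rung from $(5,4)$ to $(5,6)$. Put the cap and the cup that link this rung to $(r^+,t)$ at $(3,7)$ and $(3,1)$. The other quadrants are drawn by reflection, where reflection in the horizontal axis exchanges caps with cups and heads with feet. This is the drawing of Figure~\ref{fig:crossing}.

Draw the remaining ordinary rungs of each stretch as evenly spaced vertical segments of length $2$, centered on the wire. Consecutive rungs are at horizontal distance at most $1$. Put the cap and the cup of their link at the middle abscissa, one unit above the higher head and one unit below the lower foot, respectively. This part of the drawing is upward, does not cross itself, and stays within vertical distance $3$ of the wire. Two wires have vertical distance at least $10$, except within horizontal distance $5$ of a common crossing. Moreover, the picture of a crossing stays within vertical distance $7$ of its wires, while other wires in that column are at distance at least $20$ from both. Hence different parts of the drawing do not cross.

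\medskip\noindent\textbf{Property 2.} Caps are sinks, cups are sources, and no path passes through a palette from one terminal to the other. This gives the claim about joints. In particular no path leaves a palette and returns to it, so its sets are ordered by inclusion.

Consider a cap on $\{p,q\}$. One of its joints, say $p$, is a joint $t$ or the head of an ordinary rung. There are only caps above $p$ and there is no joint below it. Another common upper bound would therefore be a cap on $\{p,q'\}$ with $q<q'$. This is impossible: the partner of $l^+$ or $r^+$ in a cap is always $t$, while the partner of $l^-$ or $r^-$ belongs to an ordinary rung. The argument for cups is symmetric.

A directed path contains at most two joints, and they are consecutive on it. A subpath without joints is a single cap or cup, or a chain of nonempty proper subsets of $[d]$. So the height is at most $2+2(d-1)=2d$. The joints $s$ and $t$ have degree at most $6$, and all other vertices have degree at most $4$.

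\medskip\noindent\textbf{Property 3.} Fix an embedding. For each rung $(z,w)$ we have $z\not\le w$, so by Lemma~\ref{lem:palette} exactly one coordinate reverses $(z,w)$. Call it the color of the rung. If $v\le z$ and $w\le u$, then any coordinate that reverses $(v,u)$ also reverses $(z,w)$, and so equals this color.

Let $v$ and $u$ be the cup and the cap of a link. By Property~2 we have $v\not\le u$. Some coordinate reverses $(v,u)$, so the two linked rungs have the same color.

Now consider a crossing. Let $v,v'$ be the inner cups on $\{s,r^-\}$ and $\{s,l^-\}$, and let $u,u'$ be the inner caps on $\{l^+,t\}$ and $\{r^+,t\}$. The joints above $v$ are $s,r^-,r^+$, and the joints below $u$ are $l^-,l^+,t$. Hence $v\not\le u$, and a coordinate that reverses $(v,u)$ is the color of both $(s,l^-)$ and $(r^+,t)$. In the same way $v'\not\le u'$, and a coordinate that reverses $(v',u')$ is the color of both $(l^+,t)$ and $(s,r^-)$. Thus all rungs of a ladder have one color, which we give to its wire. Since
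\[
v<r^-<r^+<u'\qquad\text{and}\qquad v'<l^-<l^+<u,
\]
Remark~\ref{rem:conflict} shows that the two wires of the crossing have different colors.

\medskip\noindent\textbf{Property 4.} This follows from Lemmas~\ref{lem:good} and~\ref{lem:exists} of the next section.
\end{proof}

Taking $d=4$ gives the following.

\begin{corollary}
Unless P${}={}$NP, the dimension of planar posets cannot be approximated in polynomial time within a factor smaller than $5/4$.
\end{corollary}

\section{From Colorings to Embeddings}\label{sec:embedding}

Fix a $d$-coloring of $W$ and give each rung the color of its wire. We first show that it is enough to find suitable positions for the joints and for one more point on each rung. We then choose a route for every stretch and lay the ladders along these routes.

\subsection{Good Placements}

For each rung $(z,w)$ we introduce a new symbol $m$, its \emph{center}. Joints and centers are called \emph{nodes}. We single out the following sets of nodes, called \emph{blocks}.
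\begin{itemize}
\item Every single node is both a \emph{lower} and an \emph{upper} block.
\item Every rung gives a lower block $\{m,w\}$ and an upper block $\{z,m\}$.
\item The two joints of a cup form a lower block, and those of a cap form an upper block. For an inner cup or cap these joints are the terminals of a rung, and we include the center of that rung in the block.
\end{itemize}
Each element of $P$ thus has a block. For a joint it is its singleton. For a set of a palette it is $\{m,w\}$ if the set is low and $\{z,m\}$ if it is high.

A lower block $\sigma$ and an upper block $\tau$ are \emph{related} if they share a node, or if some joint of $\sigma$ is below some joint of $\tau$ in $P$. Given a map $g$ from the nodes to $\R^d$, coordinate $i$ \emph{separates} $\sigma$ from $\tau$ if $\min_{p\in\sigma}g_i(p)>\max_{q\in\tau}g_i(q)$. We call $g$ a \emph{good placement} if the following hold.
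\begin{enumerate}
\item[(G1)] At each crossing, $g(l^-)\le g(l^+)$ and $g(r^-)\le g(r^+)$.
\item[(G2)] For each rung of color $c$ we have $g_c(z)>g_c(m)>g_c(w)$, and $g_i(z)<g_i(m)<g_i(w)$ for all $i\ne c$.
\item[(G3)] If a lower block $\sigma$ and an upper block $\tau$ are unrelated, then some coordinate separates $\sigma$ from $\tau$.
\end{enumerate}

\begin{lemma}\label{lem:good}
If a good placement exists, then $P$ embeds into $\R^d$.
\end{lemma}

\begin{proof}
Let $f$ agree with $g$ on the joints. Map each cap to the maximum, and each cup to the minimum, of the images of its two joints. For a rung of color $c$, fix a bijection $\pi:[d-1]\to[d]\setminus\{c\}$. For a set $S$ of its palette and $i\in[d-1]$, put
\[
f_{\pi(i)}(S)=\begin{cases}g_{\pi(i)}(m)+\eta& i\in S,\\ g_{\pi(i)}(m)-\eta& i\notin S,\end{cases}
\qquad
f_c(S)=\begin{cases}g_c(z)+\eta& d\in S,\\ g_c(w)-\eta& d\notin S.\end{cases}
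\]
Here $\eta>0$ is less than half of every positive difference $g_j(p)-g_j(q)$.

On the sets of one palette, $f$ is an embedding of the inclusion order. By (G2) we have $g(z)\le f(Y_{d-1})$ and $f(X_{d-1})\le g(w)$. Together with (G1), this shows that $f$ respects every arc of $D$. Condition (G2) also shows that, up to an error of $\eta$ in each coordinate, $f$ sends joints, cups and low sets to the minimum of $g$ over their blocks. Likewise it sends joints, caps and high sets to the maximum.

Let $x\not\le y$, where $x$ and $y$ are not sets of the same palette. We must find a coordinate that reverses $(x,y)$.

Suppose first that $x$ is a high set of a rung $(z,w)$ with center $m$ and color $c$. If $y$ is an inner cap on $\{z,w\}$, then $f_c(x)=g_c(z)+\eta>f_c(y)$. Otherwise, let $\tau$ be the block of $y$ if that block is upper, and a single joint of that block if not. Then $\tau$ is an upper block that does not contain $m$, so some coordinate $i$ separates $\{m\}$ from $\tau$. Hence
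\[
f_i(x)\ge g_i(m)-\eta>\max_{q\in\tau}g_i(q)+\eta\ge f_i(y).
\]
The case where $y$ is a low set is symmetric.

Suppose now that $x$ is not a high set and $y$ is not a low set. If $x$ is a cap, then by Property~2 one of its joints $p$ satisfies $p\not\le y$. Since $f(p)\le f(x)$, we may replace $x$ by $p$. Similarly, if $y$ is a cup we may replace it by one of its joints. Now $x$ has a lower block $\sigma$ and $y$ has an upper block $\tau$.

No joint of $\sigma$ is equal to or below a joint of $\tau$, since that would give $x\le y$. If $\sigma$ and $\tau$ shared a center, then one of them would be the block of an inner cup or cap, and they would also share a joint. So they are unrelated, and the coordinate given by (G3) reverses $(x,y)$.
\end{proof}

\subsection{Routes}

Let $H=\{x\in\R^d:\sum_i x_i=0\}$. Its dimension is $d-1\ge3$. For a color $c$, a \emph{$c$-root} is a vector $e_i-e_j$ with $i,j,c$ distinct. Two vectors are \emph{$c$-compatible} if there are $i,j\ne c$ such that both vectors are positive in coordinate $i$ and both are negative in coordinate $j$. A ladder of color $c$ will be able to turn between any two $c$-compatible directions.

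\begin{lemma}\label{lem:loop}
For any $c$-roots $\alpha,\beta$ there are integer vectors $\delta_1,\dots,\delta_\ell\in H$, with $\ell\ge2$ and sum zero, such that consecutive terms of $\alpha,\delta_1,\dots,\delta_\ell,\beta$ are $c$-compatible.
\end{lemma}

\begin{proof}
If two $c$-roots have the same positive index or the same negative index, then both are $c$-compatible with their sum. There are at least three indices other than $c$, so any two $c$-roots are connected by such changes of one index. Hence there is a sequence of $c$-roots and sums of two $c$-roots, with consecutive terms $c$-compatible, that starts with $\alpha$, ends with $\beta$, and contains every $c$-root.

The negative of the sum of this sequence is an integer vector of $H$ that vanishes in coordinate $c$. It is therefore a sum of $c$-roots. So we can make the total zero by replacing roots of the sequence with positive integer multiples of themselves, which does not affect compatibility.
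\end{proof}

We fix one such sequence for each of the $O(1)$ triples $(c,\alpha,\beta)$.

To the $k$-th crossing assign the point $o=3k(e_1-e_2)$. Let $a$ and $b$ be the colors of its rising and falling wires. Since $a\ne b$ and $d\ge4$, we can choose $a',b'\in[d]$ so that $a,b,a',b'$ are distinct. The \emph{direction} of the rising wire at this crossing is the $a$-root $e_{b'}-e_b$. The direction of the falling wire is the $b$-root $e_a-e_{a'}$. The four segments from $o$ to $o\pm(e_{b'}-e_b)$ and $o\pm(e_a-e_{a'})$ are the \emph{arms} of the crossing. Arms of different crossings are disjoint, as the first coordinate shows.

Consider a stretch of color $c$ whose left and right crossings have points $o$ and $o'$, and let $\alpha$ and $\beta$ be the directions of its wire there. A \emph{route} for this stretch is a polygonal path in $H$ with vertices
\[
o,\quad o+\alpha,\quad p_1,\ \dots,\ p_{\ell-1},\quad o'-\beta,\quad o'
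\]
in which the vectors of consecutive segments are $c$-compatible.

\begin{lemma}\label{lem:routes}
There are routes for all stretches, each with $O(1)$ segments and with integer vertices of norm $O(n^2)$, that have the following property. Among all arms and all segments of routes, two distinct segments meet only if they are arms of one crossing or are consecutive on one route, and then only in their common endpoint.
\end{lemma}

\begin{proof}
Start with all the arms and add the routes one at a time. Take the sequence of Lemma~\ref{lem:loop}, and choose $p_k$ to be an integer point of $H$ within distance $O(n)$ of $n^2(\delta_1+\dots+\delta_k)$. The segments between the two arms then have vectors $n^2\delta_k+O(n)$, for $k\in[\ell]$. As $n$ is large, every nonzero coordinate of $\delta_k$ keeps its sign. So any such choice gives a route, and by compatibility consecutive segments meet only in their common endpoint.

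Choose $p_1,p_2,\dots$ in order. The new point $p_k$ is joined to the preceding vertex and, if $k=\ell-1$, also to $o'-\beta$. For each such neighbor $x$ and each existing segment $I$, we require $p_k$ to lie outside the affine hull of $I\cup\{x\}$. The segment $xp_k$ can then meet $I$ only in $x$, and by induction $x$ lies on no existing segment other than its own segment of this route.

This excludes $O(n)$ affine subspaces of dimension at most $2<\dim H$. If each of the first $d-1$ coordinates ranges over $M$ consecutive integers, we get $M^{d-1}$ integer points of $H$, and each excluded subspace contains at most $M^{d-2}$ of them. So some $M=O(n)$ leaves a valid choice.
\end{proof}

We use the word \emph{piece} for an arm, a segment of a route, or the single point $o$ of a crossing.

\begin{remark}\label{rem:distance}
Disjoint pieces are at distance $\Omega(n^{-4})$.
\end{remark}

Indeed, their distance is the distance between two points, a point and a line, or two non-parallel lines, all determined by integer points of norm $O(n^2)$. Its square is thus a positive quotient of integer Gram determinants, with denominator $O(n^8)$.

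\subsection{Placing the Ladders}

\begin{lemma}\label{lem:exists}
A good placement exists.
\end{lemma}

\begin{proof}
Let $\lambda=n^{-5}$ and $\mu=n^{-9}$, and recall that $N=n^8$. We first define a preliminary placement $g^0$. Every rung of color $c$ will satisfy
\begin{equation}\label{eq:rung}
g^0(z)=g^0(m)-\rho,\qquad g^0(w)=g^0(m)+\rho,\qquad\text{where }\rho=\mu e_{c'}-\lambda e_c\text{ for some }c'\ne c.
\end{equation}

At a crossing with data $o,a,b,a',b'$, let $\rho_a=\mu e_{a'}-\lambda e_a$ and $\rho_b=\mu e_{b'}-\lambda e_b$. Put
\[
\begin{aligned}
g^0(s)&=o-\rho_a-\rho_b,&\qquad g^0(l^\pm)&=o+\rho_a-\rho_b,\\
g^0(t)&=o+\rho_a+\rho_b,&\qquad g^0(r^\pm)&=o-\rho_a+\rho_b,
\end{aligned}
\]
and put each center at the midpoint of its rung. The two rungs of the rising wire have $\rho=\rho_a$, and their centers are $o-\rho_b$ and $o+\rho_b$, in this order. The two rungs of the falling wire have $\rho=\rho_b$, and their centers are $o+\rho_a$ and $o-\rho_a$.

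For a stretch, take its route and move the two endpoints to the centers of rungs $0$ and $N$. This moves the two arms by $O(\lambda)$ and preserves the signs of all coordinates of their vectors. Divide each segment into $\Theta(N)$ equal steps, with $N$ steps in total, and put the centers of the ordinary rungs at the division points, in order. Place their joints by \eqref{eq:rung}. On each arm, including its ends, use the vector $\rho$ that the wire has at that crossing. Elsewhere choose $c'$ arbitrarily. One step changes every coordinate by $O(n^{-6})$, and each coordinate that changes does so by at least $1/(2N)>2\mu$.

Let $h(p)$ be the ordinate of the joint $p$ in the drawing of Property~1. For a center, let $h$ be the average of the values at its foot and head. For a sufficiently small $\varepsilon>0$ define
\[
g(p)=g^0(p)+\varepsilon h(p)\,(1,\dots,1).
\]
All strict inequalities between coordinates under $g^0$ remain true under $g$. Since the drawing is upward, $g$ satisfies (G1) and (G2).

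To check (G3), assign a piece to each block. A block consisting only of joints and centers of one crossing gets the point $o$. Any other block lies in an ordinary rung or comes from a link, and it gets a segment of the route on which that rung or step was placed. In all cases the nodes of the block lie within $O(\lambda)$ of one point of its piece. Let $\sigma$ be a lower block and $\tau$ an unrelated upper block. By Lemma~\ref{lem:routes} there are three cases.

\medskip\noindent\textit{Case 1. The two pieces are disjoint.} Let $x,y\in H$ be the points of these pieces near $\sigma$ and $\tau$. The coordinates of $x-y$ sum to zero, so Remark~\ref{rem:distance} gives an index $i$ with $x_i-y_i=\Omega(n^{-4})$. Since $\lambda=n^{-5}$, coordinate $i$ separates $\sigma$ from $\tau$.

\medskip\noindent\textit{Case 2. The pieces are equal or consecutive segments of a route of color $c$.} By compatibility there are $i,j\ne c$ such that every step on these segments increases coordinate $i$ and decreases coordinate $j$, each by more than $2\mu$. In these coordinates a joint is within $\mu$ of the center of its rung. Each block meets one rung or two consecutive rungs of the stretch. So if no rung of the stretch meets both blocks, then $i$ or $j$ separates $\sigma$ from $\tau$.

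Suppose that a rung with center $m$ meets both. If it contains both, then they are disjoint intervals of the sequence $z,m,w$, and by \eqref{eq:rung} coordinate $c$ or $c'$ separates $\sigma$ from $\tau$. Otherwise $\sigma$ comes from the cup of a link or $\tau$ comes from the cap of a link. Recall that the blocks are disjoint. In the first situation $\sigma$ consists of feet and $\tau$ contains no foot. In the second $\tau$ consists of heads and $\sigma$ contains no head. In coordinate $c$, the feet, centers and heads involved are within $O(n^{-6})$ of $g^0_c(m)+\lambda$, $g^0_c(m)$ and $g^0_c(m)-\lambda$, respectively. So coordinate $c$ separates $\sigma$ from $\tau$.

\medskip\noindent\textit{Case 3. Both pieces contain the point $o$ of a crossing.} Under $g^0$, every node involved is at a point $o+\xi+\zeta$. Here $\xi$ lies on the polygonal line through
\[
e_a-e_{a'},\quad -\rho_a,\quad \rho_a,\quad e_{a'}-e_a,
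\]
and $\zeta$ lies on the analogous line for $b$. Along the first line coordinate $a'$ strictly increases, coordinate $a$ strictly decreases, and all other coordinates are zero. So coordinates $a$ and $a'$ order these nodes in opposite ways, and the same holds for $b$ and $b'$.

Project to the coordinates $(b',a')$, taking $o$ as the origin. The rising ladder now has vertical rungs, with feet and heads at ordinates $-\mu$ and $\mu$. The falling ladder has horizontal rungs, with feet and heads at abscissas $-\mu$ and $\mu$. The ladders overlap only in the square $[-\mu,\mu]^2$, whose sides are the four rungs of the crossing. The convex hull of each block is a point or an axis-parallel segment. If the hulls of $\sigma$ and $\tau$ are disjoint, then their ranges in $a'$ or in $b'$ are disjoint. One of $a,a',b,b'$ then separates $\sigma$ from $\tau$.

If the hulls meet, then the blocks contain nodes at the same position. (Here we use that the blocks of inner caps and cups include a center.) As the blocks are unrelated, this means that $r^+\in\sigma$ and $r^-\in\tau$, or that $l^+\in\sigma$ and $l^-\in\tau$.
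\begin{itemize}
\item In the first situation, the only other node that $\sigma$ can contain is the next foot of the rising ladder. The only other node that $\tau$ can contain is the next head of the falling ladder.
\item In the second, these possible other nodes are the previous foot of the falling ladder and the previous head of the rising ladder, respectively.
\end{itemize}
In both situations $\min_{p\in\sigma}g^0_{b'}(p)\ge\max_{q\in\tau}g^0_{b'}(q)$. Moreover, in the drawing of Property~1 all nodes of $\sigma$ are above the crossing and all nodes of $\tau$ are below it. So the inequality becomes strict under $g$, and coordinate $b'$ separates $\sigma$ from $\tau$.
\end{proof}

\section{Conclusions}

We have shown that $d$-\textsc{Dimension} is NP-complete for planar posets for every $d\ge4$, even with bounded height and degree. The most immediate remaining question is the case $d=3$. There the hyperplane $H$ is a plane, so ladders can no longer be routed around each other, and a different construction seems to be needed. Our instances also have cover graphs of unbounded treewidth, and it would be interesting to know whether hardness persists when the diagram is planar and the treewidth is bounded.

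\end{document}
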